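\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\mm}{/\!/}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Kos}{Kos}

\title[Equivariant elliptic cohomology of compact Lie groups]{Equivariant elliptic cohomology of compact Lie groups under conjugation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
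For a compact simply connected simple Lie group $G$ acting on itself by conjugation, possibly twisted by an automorphism, we compute the ring $\TMF^*_G(G)$ integrally. It is generated by one unit, and is free over $\TMF^*$ of rank the dual Coxeter number. We also compute the equivariant elliptic cohomology of $G$ at every non-zero level in terms of representations of the loop group, and its non-equivariant elliptic cohomology in terms of theta constants.
\end{abstract}

\maketitle

\section{Introduction}

Brylinski and Zhang \cite{bz} identified the equivariant K-theory $K^*_G(G)$ of a compact simply connected simple Lie group $G$, acting on itself by conjugation, with the K\"ahler differentials of the representation ring. Their theorem refines Hodgkin's calculation of $K^*(G)$ \cite{hodgkin}. It is also the untwisted companion of the theorem of Freed, Hopkins and Teleman \cite{fht}, according to which the twisted groups are free on the irreducible positive energy representations of the loop group $LG$. Hu, Kriz and Somberg \cite{hks} added an involution, and interpreted $K_G(G)$ by means of Hochschild homology and finite representations of $LG$.

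In this paper we prove analogues in elliptic cohomology of the theorems of Brylinski--Zhang, Freed--Hopkins--Teleman and Hodgkin, for every such $G$ and without inverting any prime. The main result (Theorem \ref{tmain}) is an isomorphism of rings
\begin{equation}\label{eintro}
\TMF^*_G(G)\cong \TMF^*[x]\Big/\prod_{i=0}^{r}(x^{g_i}-1).
\end{equation}
Here $\TMF_G$ is the genuine equivariant theory of topological modular forms of Lurie \cite{lurie} and Gepner--Meier \cite{gm}, $r$ is the rank of $G$, $g_0=1$, and $g_1,\dots,g_r$ are the coefficients of the coroot of the highest root. The rank of \eqref{eintro} is therefore the dual Coxeter number $h=\sum g_i$. There is a similar formula for conjugation twisted by an automorphism $\alpha$. When $\alpha$ is an involution, this is the action in which the orbit of $1$ is the symmetric space $G/G^\alpha$. (We do not compute the $G\rtimes\Z/2$-equivariant groups.)

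Unlike $K^*_G(G)$, which as an abstract ring depends only on $r$, the ring \eqref{eintro} detects non-toral phenomena in $G$. The roots of the relation, with their multiplicities, match the components of the space of commuting triples found by Witten \cite{witten} and Borel, Friedman and Morgan \cite{bfm}. The generator $x$ is obtained from the twisting of level one in much the same way as the generators of $K^*_G(G)$ are obtained from representations. One may expect such a class because cohomology classes of degree three, which twist K-theory, give units in $\TMF$ \cite{abg}.

The other two results are local on the moduli stack of elliptic curves. At level $k>0$, the equivariant elliptic cohomology of $G$ splits into summands indexed by the irreducible level $k$ representations of $LG$. Each summand is determined by the fundamental group of a centralizer, and the negative levels are dual (Theorem \ref{tlevel}). Non-equivariantly, the elliptic cohomology of $G$ is given by a Koszul complex built from theta constants (Theorem \ref{thodgkin}). It follows that the Morava K-theory $K(2)^*(G)$ at the prime $p$ has rank $2^rd$, where $d$ is the largest power of $p$ dividing one of the $g_i$. Such ranks were previously computed group by group from mod $p$ cohomology, see for example \cite{hmns}.

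The relation between the equivariant elliptic cohomology of a \emph{point}, theta functions and loop groups goes back to Grojnowski \cite{groj}, Ginzburg, Kapranov and Vasserot \cite{gkv}, Ando \cite{ando} and Lurie \cite{lurie}. See Ganter \cite{ganter} for flag manifolds with complex coefficients, and Lin and Yamashita \cite{ly} for integral results on unitary and symplectic groups. Our essential algebraic input is Looijenga's theorem \cite{looijenga} on invariant theta functions, in the form over a regular base due to Davis \cite{davis}. We use it to regard $G$-equivariant elliptic cohomology as a sheaf on a weighted projective \emph{stack}. The $G\times G$-space $G$ then corresponds to the diagonal of that stack. We construct a topological Koszul resolution of the diagonal (for the algebraic background, cf.\ \cite{beilinson,canonaco}), and deduce all three theorems from it.

Section \ref{stheta} sets up the sheaves on the weighted projective stack. Section \ref{sbz} contains the construction of $x$ and of the Koszul resolution. We prove \eqref{eintro} and its twisted version in Section \ref{smain}, and make them explicit in Section \ref{sex}. Non-zero levels are treated in Section \ref{slevel}, and the non-equivariant theory in Section \ref{snon}.

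\section{Equivariant elliptic cohomology and theta functions}\label{stheta}

Throughout, $T$ is a maximal torus of $G$ and $W$ is the Weyl group. We work in $\infty$-categories, and write $\otimes$ for the smash product of modules.

By an \emph{elliptic ring} we mean the $E_\infty$ ring $R$ which the Goerss--Hopkins--Miller--Lurie sheaf assigns to an affine scheme $\Spec R_0$ \'etale over the moduli stack of smooth elliptic curves. Thus $R$ is even and weakly periodic, and $R_0=\pi_0R$ is smooth over $\Z$. There is an oriented spectral elliptic curve $\sE$ over $R$, with underlying curve $E$ and zero section $e$. We assume that $R_0$ is a domain whenever convenient.

For a compact abelian Lie group $K$ with character group $K^*$, the spectral scheme $\sE_K=\Hom(K^*,\sE)$ is flat over $R$, with underlying scheme $E_K=\Hom(K^*,E)$. Gepner and Meier \cite{gm} extend $*\mm K\mapsto \sE_K$, by left Kan extension, to a functor $\mathrm{Ell}$ on orbispaces. For a compact Lie group $H$ and an $H$-space $X$, one puts
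$$R_H(X)=\Gamma(\mathrm{Ell}(X\mm H),\cO),\qquad \TMF_H(X)=\lim_R R_H(X),$$
and $R^n_H(X)=\pi_{-n}R_H(X)$, and likewise for $\TMF$. For $K$ abelian, let $\cE_K(X)$ be the direct image of the structure sheaf along $\mathrm{Ell}(X\mm K)\to\sE_K$. It is a quasi-coherent $E_\infty$ algebra when $X$ is a finite $K$-complex. We use the following facts from \cite{gm}. The first two are built into the construction.

\begin{itemize}
\item[(E1)] The functors $R_H$ and $\cE_K$ take colimits to limits, and $R_H$ inverts maps which are equivalences on the fixed points of all closed abelian subgroups.
\item[(E2)] Both are functors of the orbispace. Hence $R_H(H\times_KX)=R_K(X)$. In the abelian case, $\cE_K(K\times_{K'}X)$ is the direct image of $\cE_{K'}(X)$, and if $N\subseteq K$ acts freely on $X$, then $\cE_{K/N}(X/N)$ is the direct image of $\cE_K(X)$.
\item[(E3)] The functor $\cE_{S^1}$ takes products of finite $S^1$-complexes to tensor products.
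\end{itemize}

\begin{lemma}\label{lkun}
Let $\phi$ be a homomorphism from a compact abelian Lie group $K$ to a torus $T'$. For a finite $T'$-complex $X$ and a finite $K$-complex $X'$, the maps
$$\phi^*\cE_{T'}(X)\to\cE_K(X),\qquad \cE_K(X)\otimes\cE_K(X')\to\cE_K(X\times X')$$
are equivalences.
\end{lemma}

\begin{proof}
For $X'=K/K'$, the second map is the direct image of the base change map $i^*\cE_K(X)\to\cE_{K'}(X)$ along the affine morphism $i:\sE_{K'}\to\sE_K$. So for a given $X$, the first assertion for all $\phi$ implies the second. By the same observation, (E3) gives the first assertion for inclusions $K\subseteq S^1$.

Base change along a surjection $\psi:K\to K''$ holds for every finite $K''$-complex, since for an orbit $K''/N$ it says that $\sE_{\psi^{-1}N}=\sE_K\times_{\sE_{K''}}\sE_N$. This proves the lemma for $T'=S^1$. By two out of three, it then holds for the unit circle $X=S(\chi)$ of a character $\chi$ of any torus, and hence for products of such circles. Every orbit of a torus is such a product.
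\end{proof}

In particular, the reduced sheaf $\widetilde\cE_K(S^V)$ of a complex representation $V$ is locally free of rank one. It is the tensor product, over the weights of $V$, of the pullbacks of the ideal of $e$. Using the Bruhat cells, we see that $\cE_T(G/T)$ is locally free of rank $|W|$.

The next lemma uses a standard argument with Euler classes, cf.\ \cite{mnn}.

\begin{lemma}\label{ldesc}
For every $G$-space $X$, we have
$$R_G(X)\simeq\Tot R_G(X\times (G/T)^{\bullet+1}).$$
\end{lemma}

\begin{proof}
Put $J=|(G/T)^{\bullet+1}|$. By (E1) and (E2), it suffices to show that $R_K(X)\to R_K(X\times J)$ is an equivalence for all closed abelian $K\subseteq G$ and all $K$-spaces $X$. By the descending chain condition, we may assume this for the proper closed subgroups of $K$. If $K$ is topologically generated by two elements, then it lies in a maximal torus, because $G$ is simply connected \cite{borel}. In that case $J$ is $K$-contractible.

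Otherwise $K$ maps onto $(\Z/p)^3$ for some prime $p$. Let $V$ be the sum of the non-trivial characters of this quotient. No elliptic curve over a field contains $(\Z/p)^3$, so at every point of $E_K$ one of these characters vanishes. Thus $\widetilde\cE_K(S^V)\to\cO$ is locally multiplication by a nilpotent function. By Lemma \ref{lkun}, the reduced cohomology of $X_+\wedge S^{\infty V}$ vanishes for finite $X$, and hence for all $X$. We may therefore replace $X$ by $X\times S(\infty V)$. All isotropy groups of this space are proper, so the induction hypothesis applies.
\end{proof}

We now turn to theta functions. Write $\sA=\sE_T$ and $A=E_T$. Let $q$ be the $W$-invariant quadratic form on the coroot lattice with value $1$ on the short coroots, and write $q=\sum\chi_j\chi_j'$ with $\chi_j,\chi'_j\in T^*$. Let $L$ be the tensor product of the pullbacks along $(\chi_j,\chi_j'):A\to E\times E$ of the Poincar\'e bundle
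$$m^*O(e)\otimes(O(-e)\boxtimes O(-e)),$$
normalized to be trivial along the zero section; here $m$ is the addition. By the theorem of the cube, $L$ depends only on $q$, and $[n]^*L\cong L^{n^2}$. It is ample. A line bundle on $A$ which is trivialized along the zero section has no non-trivial automorphisms, so $W$ and the diagram automorphisms act on $L$.

A reflection $s=s_\beta$ acts trivially on $L$ over its fixed locus. To see this, choose a weight $\omega$ with $\langle\omega,\beta^\vee\rangle=1$. Then $q$ is an integer multiple of $\omega\cdot s\omega$ plus a quadratic form in $s$-invariant weights, and the flip acts trivially on the Poincar\'e bundle along the diagonal. Thus $L$ is the theta bundle $\Theta_Y$ of \cite{davis}. Put
$$S=\bigoplus_{k\geq0}S_k,\qquad S_k=H^0(A,L^k)^W.$$
After base change along an embedding $R_0\subset\C$, the module $S_k$ has a basis indexed by the dominant weights of $LG$ of level $k$,
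\begin{equation}\label{eweights}
\lambda=\sum_{i=0}^r m_i\Lambda_i,\qquad m_i\geq 0,\quad\sum m_ig_i=k .
\end{equation}
One may take the $W$-orbit sums of the classical theta series, which span the same space as the characters of level $k$ \cite{kp}. A diagram automorphism permutes this basis in the same way as it permutes the weights.

\begin{theorem}[Looijenga \cite{looijenga}, Bernstein--Schwarzman \cite{bs}, Friedman--Morgan \cite{fm}, Davis \cite{davis}]\label{tloo}
Zariski locally on $\Spec R_0$, we have
\begin{equation}\label{epoly}
S=R_0[\theta_0,\dots,\theta_r],\qquad \theta_i\in S_{g_i}.
\end{equation}
\end{theorem}

The first three references work over $\C$. Davis proves that $\Spec S$ is an affine space bundle over any regular base \cite[Theorem 4.3.2, Lemma 4.3.3]{davis}. A smooth non-negatively graded algebra with $S_0=R_0$ is locally polynomial on homogeneous generators, and their degrees can be read off over $\C$.

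Call $R$ \emph{small} if $\pi_2R$ is free and \eqref{epoly} holds. The small elliptic rings form a covering sieve, so they suffice for computing $\TMF_G(X)$. \emph{From now on, $R$ is small.}

Let $U\subset\Spec S$ be the complement of the locus $\theta_0=\dots=\theta_r=0$, and let
$$\cP=[U/\Gm]$$
be the corresponding weighted projective stack. The $\Gm$-torsor $\widehat A=\Spec_A\bigoplus_{k\in\Z}L^k$ satisfies $\widehat A/W=U$. Both $\widehat A$ and $U$ are regular, so the finite map $\widehat A\to U$ is flat. Hence $A\to\cP$ is finite, flat and surjective, and it pulls $O(1)$ back to $L$.

We next recover $\cP$ from topology. For a compact $G$-manifold $X$, let
$$X_n=G\backslash(X\times G^{n+1}),$$
with $T^{n+1}$ acting by right translations. Omitting and repeating coordinates makes $X_\bullet\mm T^{\bullet+1}$ a simplicial orbispace, equivalent to $(X\times(G/T)^{\bullet+1})\mm G$. Let $\sY_n$ be the relative spectrum of $\cE_{T^{n+1}}(*_n)$ over $\sA^{n+1}$, and let $Y_n$ be its underlying scheme. We regard $\cE_{T^{n+1}}(X_n)$ as a sheaf on $\sY_n$.

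The kernel of each projection $T^{n+1}\to T$ acts freely on $X_n$. It follows that each projection $Y_n\to A$ is finite. By (E2) and Lemma \ref{lkun}, the direct image of $\cE_{T^{n+1}}(X_n)$ along it is
$$\cE_T(X)\otimes\cE_T(G/T)^{\otimes n}.$$
Thus the projections $\sY_n\to\sA$ are flat, and $\cE_{T^{n+1}}(X_n)$ is the pullback of $\cE_T(X)$ along any of them. These sheaves therefore form an $E_\infty$ algebra $\cE_G(X)$ in the symmetric monoidal category
$$\cC_G=\Tot \mathrm{QCoh}(\sY_\bullet).$$
Write $\cO$ for the unit of $\cC_G$ and $\Gamma(F)$ for the spectrum of maps $\cO\to F$. By Lemma \ref{ldesc},
\begin{equation}\label{egamma}
\Gamma(\cE_G(X))=R_G(X).
\end{equation}

The same definitions apply to $G\times G$, giving the simplicial object $\sY_\bullet\times\sY_\bullet$. They also apply to the trivial group, giving the category of $R$-modules and the function spectrum $\cE_1(X)=F(X_+,R)$. If $\phi:H\to H'$ is a homomorphism between these groups which preserves the maximal tori, then Lemma \ref{lkun} gives
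\begin{equation}\label{ebase}
\phi^*\cE_{H'}(X)\simeq\cE_H(X).
\end{equation}

\begin{proposition}\label{pcech}
The simplicial scheme $Y_\bullet$ is isomorphic, over $A^{\bullet+1}$, to the \v Cech nerve $Z_\bullet$ of $A\to\cP$.
\end{proposition}

\begin{proof}
The nerve $A\times W^\bullet$ of the action of $W$ maps to $Y_\bullet$, by the inclusion of the normalizer of $T$ in $G$. It also maps to $Z_\bullet$. All three are finite over $A^{\bullet+1}$. It suffices to show that $O_{Y_n}$ and $O_{Z_n}$ inject into $O_{A\times W^n}$ with the same image, as the resulting isomorphisms are then automatically simplicial.

After taking direct images along the zeroth projection to $A$, the two maps for a given $n$ become the $n$-th tensor powers of those for $n=1$. So we have to compare two maps from locally free sheaves of rank $|W|$ to $\prod_WO_A$. Since $A$ is regular, it is enough to do so at the points $a\in A$ of codimension at most one.

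For $w\in W$, the Smith normal form shows that $\ker(w-1)\subseteq A$ is flat over $R_0$, of pure codimension equal to the rank of $w-1$. Also $\ker(s_\beta-1)=\ker\beta$, because coroots are primitive in the coroot lattice. There are therefore two possibilities. Either the inertia group of $a$ is trivial and no root vanishes at $a$, or the inertia group is $\{1,s_\beta\}$ and the only roots vanishing at $a$ are $\pm\beta$. In the second case, $a$ is a generic point of $\ker\beta$. It then has residue characteristic $0$, so $\ker\beta$ is reduced at $a$. We claim that both maps are isomorphisms at $a$ in the first case, and that in the second case both are injective with image
\begin{equation}\label{egkm}
\{(f_w)\mid f_w\equiv f_{s_\beta w}\bmod\mathfrak m_a\}.
\end{equation}

For $Y_1$, the map is $\pi_0$ of the restriction $\cE_T(G/T)\to\cE_T((G/T)^T)$. Let $K\subseteq T$ be the common kernel of the characters vanishing at $a$. An orbit $T/K'$ contributes to the stalk at $a$ only if $K\subseteq K'$, so we may replace $G/T$ by $(G/T)^K$. In the first case this is $(G/T)^T$. In the second, it is a disjoint union of spheres $S^\beta$ joining $wT$ to $s_\beta wT$, which gives \eqref{egkm}.

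For $Z_1$, pull back along $\widehat A\to A$, so that $Z_1$ becomes $\widehat A\times_U\widehat A$. Let $C$ be the strict henselization of $\widehat A$ at the generic point over $a$. This point has the same inertia group $I$ as $a$, because reflections act trivially on $L$ over their fixed loci. Over $C$, our map is a product of copies of $C\otimes_{C^I}C\to\prod_IC$. If $I=1$, we are done. Otherwise $C$ has a uniformizer $t$ with $s_\beta t=-t$, and $C=C^I\oplus C^It$. The corresponding basis maps to $(1,1)$ and $(t,-t)$, which again gives \eqref{egkm}.
\end{proof}

By flat descent, an object $F\in\cC_G$ now has quasi-coherent homotopy sheaves $\pi_tF$ on $\cP$, and they detect equivalences. The same holds for $\cC_{G\times G}$ and $\cP\times\cP$.

Call an open substack $V\subseteq\cP$ \emph{basic} if it is the non-vanishing locus of a non-constant monomial in the $\theta_i$. Its preimages in $Y_\bullet$ are affine. It is the quotient of an affine scheme by $\Gm$, so it has no higher quasi-coherent cohomology. The spectral sequence of the totalization therefore collapses, and
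\begin{equation}\label{ebasic}
\pi_t\Gamma(V,F)=H^0(V,\pi_tF).
\end{equation}
This also holds for products of basic opens in $\cP\times\cP$. Using the cover by the loci $\theta_i\neq0$, we conclude that $\Gamma$ preserves colimits, and we obtain a spectral sequence
$$H^s(\cP,\pi_tF)\Rightarrow\pi_{t-s}\Gamma(F),\qquad 0\leq s\leq r.$$
The usual \v Cech calculation gives $H^0(\cP,O(k))=S_k$, and $H^s(\cP,O(k))=0$ for $s\neq0,r$. It also shows that multiplication is a perfect pairing
\begin{equation}\label{eserre}
S_k\otimes H^r(\cP,O(-h-k))\to H^r(\cP,O(-h))\cong R_0 .
\end{equation}

Finally, we need to lift the sheaves $O(k)$. By a line bundle in $\cC_G$ we mean an object whose value on $\sA$ is locally equivalent to the structure sheaf. A \emph{rigidification} is a trivialization of its restriction to the trivial group. On $\cP$, it means a trivialization along the image of $0\in A$.

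\begin{lemma}\label{lpic}
The space of rigidified line bundles in $\cC_G$ is discrete, and $F\mapsto\pi_0F$ identifies it with the group of rigidified line bundles on $\cP$.
\end{lemma}

\begin{proof}
Line bundles on $\sY_n$ and on $Y_n$ are classified by the Zariski sheaves of spectra $\Sigma gl_1\cO$ and $\Sigma HO^\times$. The fiber of the map between them is the limit of its Postnikov tower, whose layers are $\Sigma^{t+1}H(O\otimes\pi_tR)$ for $t\geq1$. We have $R\Gamma(\cP,O)=R_0$. So for each layer, restriction from $Y_\bullet$ to the zero section is an equivalence on totalized sections, and the same then holds for the whole fiber. Hence the two spaces of rigidified line bundles agree. The second is discrete because $H^0(\cP,O^\times)=R_0^\times$.
\end{proof}

We obtain a symmetric monoidal functor $\Z\to\cC_G$, $k\mapsto\cO(k)$, with $\pi_0\cO(k)=O(k)$. Since no choices are involved, it is natural in $R$, and it is preserved by the diagram automorphisms. We write $F(k)=F\otimes\cO(k)$. The spectral sequence gives
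\begin{equation}\label{ecoh}
\begin{array}{ll}
\pi_*\Gamma(\cO(k))=S_k\otimes_{R_0}\pi_*R&\text{for $k\geq0$},\\[1ex]
\Gamma(\cO(k))=0&\text{for $-h<k<0$},\\[1ex]
\Gamma(\cO(-h))\simeq\Sigma^{-r}R.&
\end{array}
\end{equation}
In particular, $\theta_i$ may be regarded as a map $\cO(-g_i)\to\cO$.

\section{The elliptic Brylinski--Zhang construction}\label{sbz}

Let $G\times G$ act on $G$ by $(a,b)y=ayb^{-1}$, and put
$$D=\cE_{G\times G}(G).$$
Let $\cO(i,j)\in\cC_{G\times G}$ be the external product of $\cO(i)$ and $\cO(j)$. We write $\Delta$ for the diagonals of both $G$ and $\cP$. By \eqref{ebase}, $\Delta^*D$ is the sheaf $\cE_G(G)$ of the conjugation action. The fixed point $1\in G$ thus gives a map of algebras $\epsilon:\Delta^*D\to\cO$.

\begin{lemma}\label{ldiag}
The odd homotopy sheaves of $D$ vanish, and $\epsilon$ induces an isomorphism $\pi_0D\cong\Delta_*O_\cP$. For all $i,j$, it also induces an equivalence
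\begin{equation}\label{ediag}
\Gamma(D(i,j))\simeq\Gamma(\cO(i+j)).
\end{equation}
\end{lemma}

\begin{proof}
The $T\times T$-space $G$ is $*_1$. So the value of $D$ on $\sA\times\sA$ is the structure sheaf of $\sY_1$, which is even. The pullback of $\Delta_*O_\cP$ to $A\times A$ is $O_{Z_1}$. By Proposition \ref{pcech}, the map $\pi_0D\to\Delta_*O_\cP$ therefore pulls back to an endomorphism of the scheme $Y_1$ over $A\times A$. Above the open subset of $A$ on which $W$ acts freely, $Y_1$ is the disjoint union of the graphs of the elements of $W$, so the endomorphism is the identity there. This part of $Y_1$ is dense, and $Y_1$ is reduced and separated. Hence the endomorphism is the identity.

By \eqref{ebasic}, the map \eqref{ediag} is now an equivalence over each product of basic opens. It is therefore an equivalence by Mayer--Vietoris.
\end{proof}

Let
$$\Lambda=\bigoplus_{k\in\Z}\cO(k,-k)\in\cC_{G\times G}.$$
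As the colimit of a symmetric monoidal functor, this is an $E_\infty$ algebra. The summand $k=1$ gives an invertible section $\xi$ of $\Lambda(-1,1)$. The algebra $\Delta^*\Lambda$ is the group algebra $\cO\wedge\Z_+$, so it has an augmentation to $\cO$.

Consider the subcategory generated under colimits by the $\cO(i,j)$. For $F$ in this subcategory, \eqref{ediag} shows that maps $F\to D$ are the same as maps $\Delta^*F\to\cO$. The subcategory contains $\Lambda$ and is closed under tensor products, so the bar resolution presents $\Lambda$ as a colimit of free $E_\infty$ algebras on its objects. Hence $E_\infty$ maps $\Lambda\to D$ are the same as $E_\infty$ maps $\Delta^*\Lambda\to\cO$. The augmentation thus determines, up to contractible choice, an $E_\infty$ map
\begin{equation}\label{elambda}
\Lambda\to D.
\end{equation}

Now let $\alpha$ be a diagram automorphism, and let $G_\alpha$ denote $G$ with the action $g\cdot y=gy\alpha(g)^{-1}$. Pull \eqref{elambda} back along $(1,\alpha):G\to G\times G$, and let $x$ be the image of $\xi$. Since $\alpha$ preserves the functor $k\mapsto\cO(k)$, we get an $E_\infty$ map
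$$\cO[x^{\pm1}]=\cO\wedge\Z_+\to\cE_G(G_\alpha).$$
All of this is natural in $R$, and does not involve the generators $\theta_i$. By \eqref{egamma}, we therefore have maps of $E_\infty$ rings
\begin{equation}\label{ex}
R[x^{\pm1}]\to R_G(G_\alpha),\qquad \TMF[x^{\pm1}]\to\TMF_G(G_\alpha).
\end{equation}

For a sequence $v=(v_0,\dots,v_r)$ with $v_i\in S_{g_i}[x^{\pm1}]$, let $\Kos(v)$ denote the tensor product, over $\cO[x^{\pm1}]$, of the cofibers of the maps
$$v_i:\cO(-g_i)[x^{\pm1}]\to\cO[x^{\pm1}].$$

\begin{proposition}\label{pkos}
For any generators $\theta_i$ as in \eqref{epoly}, there is an equivalence of $\cO[x^{\pm1}]$-modules
$$\cE_G(G_\alpha)\simeq\Kos(x^{g_0}\theta_0-\alpha^*\theta_0,\ \dots,\ x^{g_r}\theta_r-\alpha^*\theta_r)$$
compatible with the maps from $\cO[x^{\pm1}]$.
\end{proposition}

\begin{proof}
Let $\theta'_i$ and $\theta''_i$ be the pullbacks of $\theta_i$ along the two projections of $G\times G$, and put
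$$u_i=\xi^{g_i}\theta'_i-\theta''_i:\Lambda(0,-g_i)\to\Lambda .$$
Under \eqref{ediag}, the composite of $u_i$ with \eqref{elambda} corresponds to $\theta_i-\theta_i=0$. So \eqref{elambda} extends to a $\Lambda$-module map on the cofiber $\Lambda/u_i$. Multiplying these extensions in the $\Lambda$-algebra $D$, we get
\begin{equation}\label{ekos}
\Lambda/u_0\otimes_\Lambda\dots\otimes_\Lambda\Lambda/u_r\to D.
\end{equation}
The relative spectrum of $\pi_0\Lambda$ over $\cP\times\cP$ is $[(U\times U)/\Gm]$, where $\Gm$ acts diagonally. By Lemma \ref{ldiag}, the map $\pi_0\Lambda\to\pi_0D$ is restriction to the diagonal $[U/\Gm]$. This is a closed substack, cut out by the regular sequence $u_0,\dots,u_r$. Hence both sides of \eqref{ekos} are even, and their sheaves $\pi_0$ are the same quotient of $\pi_0\Lambda$. So \eqref{ekos} is an equivalence. Now pull back along $(1,\alpha)$ and use \eqref{ebase}.
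\end{proof}

\section{The computation of equivariant TMF}\label{smain}

Let $\alpha$ be any automorphism of $G$. Write it as $\mathrm{Ad}(g)\circ\alpha_0$, where $\alpha_0$ is a diagram automorphism. Right translation by $g$ identifies $G_\alpha$ with $G_{\alpha_0}$, so we may and do assume $\alpha=\alpha_0$. Then $\alpha$ permutes the nodes $0,\dots,r$ of the affine Dynkin diagram, fixing $0$. For an orbit $o$ of this permutation, put $n_o=\sum_{i\in o}g_i$, and define
$$f_\alpha(x)=\prod_o(x^{n_o}-1).$$
This is a monic polynomial of degree $h$.

\begin{theorem}\label{tmain}
The map \eqref{ex} induces an isomorphism of graded rings
$$\TMF^*[x]/(f_\alpha(x))\cong\TMF^*_G(G_\alpha),$$
where $x$ has degree $0$. In particular, $\TMF_G(G_\alpha)$ is a free $\TMF$-module on $1,x,\dots,x^{h-1}$. The same holds with $\TMF$ replaced by any small elliptic ring.
\end{theorem}

Write $B=R[x^{\pm1}]$. We need a topological form of Cayley's description of the resultant by a Koszul complex.

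\begin{lemma}\label{lres}
For every sequence $v$, there is an element $\rho(v)\in R_0[x^{\pm1}]$ and a cofiber sequence of $B$-modules
$$B\xrightarrow{\rho(v)}B\longrightarrow\Gamma(\Kos(v)),$$
in which the second map is the unit. If $v_i=c_i\theta_i$ with $c_i\in R_0[x^{\pm1}]$, then $\rho(v)$ is a unit multiple of $c_0\cdots c_r$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{tmain} using Lemma \ref{lres}]
Let $R$ be small, with $R_0$ a domain. Put $v_i=x^{g_i}\theta_i-\alpha^*\theta_i$ and $\rho=\rho(v)$. By Proposition \ref{pkos}, $R_G(G_\alpha)$ is the cofiber of $\rho$ on $B$. The ideal $(\rho)$ is the kernel of $R_0[x^{\pm1}]\to R^0_G(G_\alpha)$, so it does not depend on the choice of the $\theta_i$. We claim that
\begin{equation}\label{eclaim}
(\rho)=(f_\alpha).
\end{equation}
For $\alpha=1$, this is the last assertion of the lemma.

In general, let $n$ be the order of $\alpha$. Pass to a connected \'etale extension $R_0\subseteq R'_0$ containing $1/n$ and the $n$-th roots of unity. Over $R'_0$ we may choose the generators so that $\alpha^*\theta_i=z_i\theta_i$ for roots of unity $z_i$. By the lemma, $\rho$ is then a unit multiple of $\prod(x^{g_i}-z_i)$ in $R_0'[x^{\pm1}]$. Compute the trace of $\alpha$ on $S_k\otimes\C$ in the monomial basis, and in the basis indexed by \eqref{eweights}. We obtain
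$$\prod_i(1-z_it^{g_i})^{-1}=\sum_k\mathrm{tr}(\alpha|S_k)\,t^k=\prod_o(1-t^{n_o})^{-1}.$$
Setting $t=x^{-1}$ gives $\prod(x^{g_i}-z_i)=f_\alpha$. Hence $\rho=cx^mf_\alpha$ for some $m\in\Z$ and $c\in R'_0$. Since $c$ is the leading coefficient of $\rho$, it lies in $R_0$.

It remains to see that $c$ is a unit of $R_0$. Let $N$ be the least common multiple of the $g_i$. Suppose that all the $v_i$ vanish at a geometric point $(u,x)$ of $U\times\Gm$. Then $x\cdot u=\alpha(u)$, so $x^n\cdot u=u$, and therefore $x^{nN}=1$. It follows that $\Kos(v)$ becomes zero when $x^{nN}-1$ is inverted. So $\rho$ divides a power of $x^{nN}-1$ in $R_0[x^{\pm1}]$. Comparing leading coefficients shows that $c$ is a unit. This proves \eqref{eclaim}, and hence the theorem for $R$.

The classes $1,x,\dots,x^{h-1}$ define a map
$$\bigoplus_{k=0}^{h-1}\TMF\to\TMF_G(G_\alpha).$$
It is the limit of the corresponding maps for small $R$, so it is an equivalence. Finally, $\pi_0\TMF$ is torsion free and embeds in the ring $\Z[j]$ of modular functions \cite{br}, and hence in $R_0$. Thus $\TMF^0_G(G_\alpha)$ embeds in $R^0_G(G_\alpha)$, and the relation $f_\alpha(x)=0$ already holds over $\TMF$.
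\end{proof}

\begin{proof}[Proof of Lemma \ref{lres}]
The object $\Kos(v)$ is the total cofiber of a cube indexed by the subsets $I\subseteq\{0,\dots,r\}$. The vertex at $I$ is $\cO(-g_I)[x^{\pm1}]$, where $g_I=\sum_{i\in I}g_i$. Unless $I$ is empty or the whole set, we have $0<g_I<h$. By \eqref{ecoh}, only two vertices survive the application of $\Gamma$, and they become $B$ and $\Sigma^{-r}B$. We get a cofiber sequence
$$B\to\Gamma(\Kos(v))\to\Sigma^{r+1}\Sigma^{-r}B,$$
natural in the cube. Its connecting map defines $\rho(v)$.

Suppose $v_i=c_i\theta_i$. There is a map from the arrow $\theta_i$ to the arrow $v_i$ which is the identity on the source and $c_i$ on the target. The tensor product of these is a map of cubes which is the identity at $I=\{0,\dots,r\}$ and $c_0\cdots c_r$ at $I=\emptyset$. Therefore $\rho(v)=c_0\cdots c_r\,\rho(\theta)$. Locally on $\cP$, one of the $\theta_i$ is invertible. So $\Kos(\theta)=0$, and $\rho(\theta)$ is a unit.
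\end{proof}

\section{Concrete computations and examples}\label{sex}

By Theorem \ref{tmain}, the ring $\TMF^*_G(G_\alpha)$ can be read off from the affine Dynkin diagram. Writing $[n]=x^n-1$, the polynomial $f_\alpha$ is as follows.
$$
\begin{array}{l|l|l}
G&\text{$\alpha$ inner}&\text{$\alpha$ an outer involution}\\ \hline
SU(2m+1)&[1]^{2m+1}&[1][2]^m\\
SU(2m)&[1]^{2m}&[1]^2[2]^{m-1}\quad(m\geq2)\\
Spin(2r+1),\ r\geq3&[1]^3[2]^{r-2}&\\
Sp(r)&[1]^{r+1}&\\
Spin(2r),\ r\geq4&[1]^4[2]^{r-3}&[1]^2[2]^{r-2}\\
G_2&[1]^2[2]&\\
F_4&[1]^2[2]^2[3]&\\
E_6&[1]^3[2]^3[3]&[1][2]^2[3][4]\\
E_7&[1]^2[2]^3[3]^2[4]&\\
E_8&[1][2]^2[3]^2[4]^2[5][6]&
\end{array}
$$
For the triality of $Spin(8)$, one gets $[1][2][3]$.

The two involutions $\alpha$ and $\gamma:g\mapsto\alpha(g)^{-1}$ studied in \cite{hks} act on $\TMF^*_G(G)$ by
$$\alpha^*x=x,\qquad\gamma^*x=x^{-1}.$$
Indeed, inner automorphisms act trivially, and the equalities may be checked over a small $R$. By \eqref{ediag}, the image of $\xi$ is the only element of $\pi_0\Gamma(D(-1,1))$ which restricts to $1$. It is therefore fixed by the diagram automorphisms. For the same reason, it is sent to its inverse by the inversion of $G$ combined with the flip of $G\times G$.

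For $\alpha=1$, a root of unity of order $d$ is a root of $f_\alpha$ of multiplicity $\mu_d=\#\{i: d\mid g_i\}$. This should be compared with the theorem of \cite{bfm} on commuting triples in $G$ up to conjugation. The Chern--Simons invariant identifies the components of that space with exactly these roots of unity, and a component of order $d$ has dimension $3(\mu_d-1)$.

\subsection{Two explicit examples}
Let $G=G_2$. Then
$$\TMF^*_{G_2}(G_2)=\TMF^*[x]/\big((x-1)^3(x+1)\big).$$
After inverting $2$, this splits into factors of ranks $3$ and $1$. On the side of commuting triples, the corresponding components are the toral one, of dimension $6$, and the isolated triple generating the non-toral subgroup $(\Z/2)^3$. Before inverting $2$ there is no such splitting, since the two roots are congruent modulo $2$.

Let $G=SU(3)$, and let $\alpha$ be complex conjugation, so that the orbit of $1$ in $G_\alpha$ is $SU(3)/SO(3)$. Then
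$$\TMF^*_G(G)=\TMF^*[x]/\big((x-1)^3\big),$$
$$\TMF^*_G(G_\alpha)=\TMF^*[x]/\big((x-1)^2(x+1)\big).$$
So the two actions give isomorphic modules but different rings.

\section{Non-zero levels and representations of the loop group}\label{slevel}

For a compact $G$-manifold $X$ and $k\in\Z$, the equivariant elliptic cohomology of $X$ at \emph{level} $k$ is
$$R^{(k)}_G(X)=\Gamma(\cE_G(X)(k)).$$
By Lemma \ref{lpic}, there is no other way of twisting by a rigidified lift of $O(k)$. By \eqref{ecoh}, the coefficients at the levels $k\geq0$ together form the ring $S$, an integral form of the ring spanned by the characters of positive energy representations of $LG$.

From now on $G$ acts on itself by ordinary conjugation, so Proposition \ref{pkos} reads
\begin{equation}\label{euntw}
\cE_G(G)\simeq\Kos\big((x^{g_0}-1)\theta_0,\dots,(x^{g_r}-1)\theta_r\big).
\end{equation}
At a positive level, the homotopy groups of the vertices of this cube form a graded piece of the complex $\Omega^*_{S/R_0}[x^{\pm1}]$, with differential $d\theta_i\mapsto(x^{g_i}-1)\theta_i$. Thus the characters of $LG$ play the role which the characters of $G$ play in \cite{bz}.

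For a weight $\lambda$ as in \eqref{eweights} with $k>0$, put
$$I_\lambda=\{i\mid m_i>0\},\qquad s_\lambda=|I_\lambda|-1,\qquad d_\lambda=\gcd\{g_i\mid i\in I_\lambda\},$$
and let
$$C_\lambda=\Z/d_\lambda\times(S^1)^{s_\lambda}.$$
This group has an intrinsic meaning. Regard $\lambda/k$ as a point of the fundamental alcove. The centralizer of the corresponding element of $G$ has the nodes outside $I_\lambda$ as its simple roots. So its fundamental group is the quotient of $\Z^{I_\lambda}$ by the vector $(g_i)$, and $C_\lambda$ is isomorphic to the Pontryagin dual of that group.

\begin{theorem}\label{tlevel}
Let $R$ be a small elliptic ring and let $k>0$. There are equivalences of $R$-modules
$$R^{(k)}_G(G)\simeq\bigoplus_\lambda R\wedge(C_\lambda)_+,\qquad
R^{(-k)}_G(G)\simeq\bigoplus_\lambda\Sigma^{-s_\lambda}R\wedge(C_\lambda)_+,$$
where $\lambda$ runs through the highest weights of the irreducible positive energy representations of $LG$ of level $k$. In particular, both modules are free of rank $\sum_\lambda2^{s_\lambda}d_\lambda$.
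\end{theorem}

The equivalences depend on the choice of the generators $\theta_i$.

\begin{proof}
Put $c_i=x^{g_i}-1$, and fix $\lambda=\sum m_i\Lambda_i$ of level $k$. By \eqref{euntw}, $\cE_G(G)(k)$ is the total cofiber of a cube $Q$ with vertices $\cO(k-g_I)[x^{\pm1}]$. We may write $Q$ as the tensor product of the arrows
\begin{equation}\label{earrow}
c_i\theta_i:\cO((m_i-1)g_i)[x^{\pm1}]\to\cO(m_ig_i)[x^{\pm1}].
\end{equation}
If $m_i>0$, the pair $(\theta_i^{m_i-1},\theta_i^{m_i})$ gives a map to \eqref{earrow} from the arrow $c_i:\cO[x^{\pm1}]\to\cO[x^{\pm1}]$. If $m_i=0$, the pair $(0,1)$ gives a map to \eqref{earrow} from the arrow $0\to\cO[x^{\pm1}]$. Tensoring these maps and applying $\Gamma$, we obtain a map of cubes of $B$-modules $Q_\lambda\to\Gamma(Q)$.

The vertex of $Q_\lambda$ at $I$ is zero unless $I\subseteq I_\lambda$. In that case it is $B$, and its generator maps to the monomial
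$$\prod_{i\in I}\theta_i^{m_i-1}\prod_{i\notin I}\theta_i^{m_i}.$$
As $\lambda$ varies, every monomial of degree $k-g_I$ occurs exactly once. Since $k-g_I>-h$, it follows from \eqref{ecoh} that $\bigoplus_\lambda Q_\lambda\to\Gamma(Q)$ is an equivalence at each vertex. Taking total cofibers, we find
\begin{equation}\label{esum}
R^{(k)}_G(G)\simeq\bigoplus_\lambda M_\lambda,\qquad M_\lambda=\bigotimes_{i\in I_\lambda}B/(x^{g_i}-1),
\end{equation}
where the tensor product is over $B$.

Now $B=R\wedge\Z_+$, and $M_\lambda$ is the spectrum of homotopy orbits for the action of $\Z^{I_\lambda}$ in which the $i$-th generator translates $\Z$ by $g_i$. This action on $\Z$ has $d_\lambda$ orbits, and its stabilizers are free abelian of rank $s_\lambda$. Hence $M_\lambda\simeq R\wedge(C_\lambda)_+$.

For the negative levels, consider the pairing
$$\Gamma(F)\otimes_B\Gamma(F^\vee(-h))\to\Gamma(\cO(-h)[x^{\pm1}])\simeq\Sigma^{-r}B$$
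for a dualizable $\cO[x^{\pm1}]$-module $F$. It is perfect for $F=\cO(n)[x^{\pm1}]$ by \eqref{eserre}, and hence for $F=\Kos(v)(k)$. The dual of $\Kos(v)$ is $\Sigma^{-r-1}\Kos(v)(h)$. Therefore $R^{(-k)}_G(G)$ is the suspension of the $B$-linear dual of $R^{(k)}_G(G)$. The $B$-linear dual of $M_\lambda$ is $\Sigma^{-s_\lambda-1}M_\lambda$, so the second formula follows from \eqref{esum}.
\end{proof}

\section{The non-equivariant elliptic cohomology of $G$}\label{snon}

Define the \emph{theta constants} by $t_i=\theta_i(0)\in R_0$. They generate the unit ideal, since the $\theta_i$ have no common zero on $A$.

\begin{theorem}\label{thodgkin}
For a small elliptic ring $R$, there is an equivalence of modules over $B=R[x^{\pm1}]$
\begin{equation}\label{ehodgkin}
F(G_+,R)\simeq B/\big((x^{g_0}-1)t_0\big)\otimes_B\dots\otimes_BB/\big((x^{g_r}-1)t_r\big).
\end{equation}
At a prime $p$, the rank of $K(2)^*(G)$ over $K(2)^*$ is $2^rd$, where $d$ is the largest power of $p$ which divides one of the $g_i$.
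\end{theorem}

For the second statement, we need to know which theta constants vanish at a supersingular point.

\begin{lemma}\label{lss}
Let $\mathfrak m\subset R_0$ be a maximal ideal of residue characteristic $p$ at which $E$ is supersingular. Then $t_i\in\mathfrak m$ whenever $d\nmid g_i$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thodgkin} using Lemma \ref{lss}]
By \eqref{ebase}, the equivalence \eqref{ehodgkin} is the restriction of \eqref{euntw} to the trivial group.

Choose $R$ and $\mathfrak m$ as in the lemma. Let $\kappa$ be the residue field, and let $p,y$ be regular parameters at $\mathfrak m$. Then $\overline R=R_{\mathfrak m}/p\otimes_R R_{\mathfrak m}/y$ is a $2$-periodic Morava K-theory of height $2$. The rank we want is the dimension over $\kappa$ of $\pi_0\oplus\pi_1$ of $\overline R\otimes_RF(G_+,R)$.

The class $x$ restricts to $1$ at the identity of $G$, so $x-1$ is nilpotent in $R^0(G)$. We may therefore replace $B$ by its localization $B'$ at the maximal ideal $(\mathfrak m,x-1)$. In $\pi_0B'$, the element $x^{g_i}-1$ is a unit multiple of $x^d-1$ whenever $d\mid g_i$, because $g_i/d$ is then prime to $p$.

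Some $t_l$ lies outside $\mathfrak m$, and $d\mid g_l$ by the lemma. The product of $\overline R$ with the $l$-th factor of \eqref{ehodgkin} thus localizes to
$$M=B'/p\otimes_{B'}B'/y\otimes_{B'}B'/(x^d-1).$$
This module is even, with $\pi_0M=\kappa[x]/(x^d-1)$. Again by the lemma, all the elements $(x^{g_i}-1)t_i$ lie in the ideal $(p,y,x^d-1)$.

If $u\in\pi_0B'$ is not a zero divisor, then $\pi_1(B'/u)=0$, so multiplication by $u$ on $B'/u$ is null. Hence every element of $(p,y,x^d-1)$ acts on $M$ by a null map. Tensoring with each of the remaining $r$ factors of \eqref{ehodgkin} therefore replaces $M$ by $M\oplus\Sigma M$, and the total dimension is $2^rd$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lss}]
Since $R_0$ is smooth over $\Z$, there is a local homomorphism $(R_0)_{\mathfrak m}\to\overline\Z_p$. We first work over $\overline\Q_p$. Choose $l$ with $d\mid g_l$. A point of $U$ whose only non-zero coordinate is $\theta_l$ is fixed by the $d$-th roots of unity in $\Gm$. The geometric fibers of $\widehat A\to U$ are $W$-orbits. So there are $a\in A(\overline\Q_p)$ and $w\in W$ such that $w$ fixes $a$ and acts on the fiber $L_a$ by a primitive $d$-th root of unity $\zeta$.

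This scalar is locally constant on $\ker(w-1)$, and every component of that group contains a torsion point. So we may take $a$ to be torsion. Let $n$ be the prime to $p$ part of its order. Since $[n]^*L\cong L^{n^2}$ equivariantly, $w$ acts on $L_{na}$ by $\zeta^{n^2}$, which still has order $d$. Every $W$-invariant section of degree not divisible by $d$ therefore vanishes at $na$.

The point $na$ has $p$-power order, and $E$ has supersingular reduction. Hence $na$ specializes to $0$, and $\theta_i(0)\in\mathfrak m$ whenever $d\nmid g_i$.
\end{proof}

For example, $K(2)^*(E_8)$ has rank $1024$, $768$ and $1280$ at the primes $2$, $3$ and $5$, and rank $256$ at all other primes.

\end{document}
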